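\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{Defi}[theo]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}

\title{The generic Torelli theorem for complete intersections of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We show that a very general complete intersection of dimension at least $2$, cut out by $c$ equations of degree at most $D$, is determined among the complete intersections of its type by its rational Hodge structure, once $c$ is large with respect to $D$. This applies for example to intersections of sufficiently many quadrics, in all dimensions $\geq2$. In particular, for each $D$, the generic Torelli theorem holds for all but finitely many families of Calabi--Yau or general type complete intersections of dimension $\geq 2$ with degrees at most $D$.
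\end{abstract}

\section{Introduction}
Let $X\subset\PP^n$ be a smooth complex complete intersection of dimension $m=n-c\geq2$, with equations $f_1,\ldots,f_c$ of degrees $d_1\geq\cdots\geq d_c\geq2$. We call $(n;d_1,\ldots,d_c)$ the type of $X$. The cohomology of $X$ which does not come from $\PP^n$ is its primitive cohomology of degree $m$. By the generic Torelli theorem for a given type we mean the following assertion.

\vspace{0.3cm}

{\it If $X$ is very general, and $X'$ is a smooth complete intersection of the same type such that the Hodge structures $H^m(X,\mathbb{Q})_{\rm prim}$ and $H^m(X',\mathbb{Q})_{\rm prim}$ are isomorphic, then $X'$ is projectively equivalent to $X$.}

\vspace{0.3cm}

It implies the more familiar statement concerning polarized integral Hodge structures. For hypersurfaces of degree $d$, it is known when $d$ does not divide $n+1$, cubic surfaces excepted, by the work of Donagi \cite{donagi}, Cox--Green \cite{coxgreen}, Voisin \cite{voisin} and Lin--Zhang \cite{linzhang}. Voisin \cite{voisin} also proved it when $d$ divides $n+1$ and is large.

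Much less is known in higher codimension, although the infinitesimal Torelli problem was solved by Flenner \cite{flennertor}. With integral coefficients, there are Torelli theorems for odd dimensional intersections of two quadrics (see \cite{donagiquad}) and for intersections of three quadrics \cite{friedmansmith}, \cite{debarre}, \cite{laszlo}. They rely on the geometry of the discriminant, which is a finite set or a plane curve. Terasoma \cite{terasoma}, for equations of the same degree, and Konno \cite{konno} extended the infinitesimal method to complete intersections whose type satisfies certain numerical conditions. Our main result covers all types of bounded degree and large codimension.

\begin{theo}\label{theomain}
For every $D\geq2$ there is an integer $c(D)$ such that the generic Torelli theorem holds for all types with $m\geq2$, $d_1\leq D$ and $c\geq c(D)$.
\end{theo}

When $X$ is not Fano, we have $n+1\leq Dc$. We thus get the following.

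\begin{coro}
Fix $D$. The generic Torelli theorem holds for all but finitely many types of Calabi--Yau or general type complete intersections with $m\geq2$ and $d_1\leq D$.
\end{coro}

\begin{rema}{\rm Some lower bound on $c$ is necessary, since even dimensional intersections of two quadrics have moduli and a locally constant Hodge structure. Our proof gives no explicit value for $c(D)$, and we do not prove that $c(D)$ can be chosen independent of $D$.}
\end{rema}

Let $S=\C[x_0,\ldots,x_n]$, with graded pieces $S^e$, and let $P=S[y_1,\ldots,y_c]$, bigraded by
$$\deg x_j=(0,1),\qquad \deg y_i=(1,-d_i).$$
The equations of $X$ form a single polynomial $F=\sum_iy_if_i\in P^{1,0}$, and we write $X=X_F$. Let $J_F$ be the ideal generated by all the partial derivatives of $F$, and put
$$R_F=P/J_F,\qquad \kappa=\sum_id_i-n-1.$$
We will use the following extension of the theory of Griffiths residues.

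\begin{theo}[\cite{terasoma}, \cite{konno}]\label{theojac}
For $0\leq q\leq m$ there are isomorphisms $R_F^{q,\kappa}\cong H^{m-q,q}(X_F)_{\rm prim}$. The infinitesimal variation of Hodge structure in the direction $u\in P^{1,0}$ corresponds to multiplication $u:R_F^{q,\kappa}\rightarrow R_F^{q+1,\kappa}$, up to a nonzero constant depending on $q$.
\end{theo}

Theorem \ref{theomain} will be deduced from an algebraic statement which involves only products of two tangent vectors. This is what allows us to include surfaces.

\begin{theo}\label{theoalg}
For every $D$ there is an integer $c(D)$ such that, for each type with $m\geq2$, $d_1\leq D$ and $c\geq c(D)$, some dense Zariski open subset of $P^{1,0}$ has the following property. If $F,\,F'$ belong to it, and if a linear isomorphism $\varphi:R_{F'}^{1,0}\rightarrow R_F^{1,0}$ identifies the kernels of the multiplication maps
$$\Sym^2R_{F'}^{1,0}\rightarrow R_{F'}^{2,0},\qquad \Sym^2R_F^{1,0}\rightarrow R_F^{2,0},$$
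then $X_F$ and $X_{F'}$ are projectively equivalent.
\end{theo}

The main point is to recognize in $R_F^{1,0}$ the classes $y_1\ell^{d_1}$, for $\ell\in S^1$, which are tangent to the deformations $f_1+t\ell^{d_1}$ of the first equation. For hypersurfaces, these are the first order Schiffer variations of Voisin \cite{voisin}, who showed that they determine the hypersurface and detected them through the higher order variation of Hodge structure. We detect them through the cotangent complex of the algebra
$$A_F=\bigoplus_qR_F^{q,0}.$$
In bidegree $(q,0)$, the symmetric differentials of order $q(d_1+1)$ on $R_F$ are polynomials in the $dx_j,\,dy_i$ alone, and the Jacobian ideal imposes no relation on them. So a part of the polynomial ring reappears among the symmetric differentials.

To compute these differentials from $A_F$, we need $R_F$ to behave in low degree like a ring of large depth. When $m$ is large, we derive this from vanishing theorems. When $m$ is small, we prove it for generic $F$ by specializing to sparse equations. This second step is close to Fr\"oberg's conjecture in bounded degree, for which we refer to \cite{bdl}, but our forms are constrained to be the derivatives of a single polynomial.

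Section \ref{secred} reduces Theorem \ref{theomain} to Theorem \ref{theoalg}. The depth statement is proved in Section \ref{secdepth} and applied to Schiffer variations in Section \ref{secschiffer}. The proof of Theorem \ref{theoalg} is completed in Section \ref{secfin}. Throughout, $D$ is fixed and all the $d_i$ lie between $2$ and $D$.

\section{Jacobian rings and the Torelli problem}\label{secred}

\subsection{Products of two tangent vectors}
We will use the following vanishing theorem for smooth complete intersections \cite[Satz 8.11]{flenner}. If $i+j<m$, then
\begin{equation}\label{eqvan}
H^i(X,\Omega_X^j(t))=0,\quad\text{unless } (i=j \text{ and } t=0)\text{ or }(i=0\text{ and }t\geq j).
\end{equation}
Note also that
\begin{equation}\label{eqkappa}
m+\kappa=\sum_i(d_i-1)-1\geq c-1.
\end{equation}
We put $B=S/(f_1,\ldots,f_c)$, $E=\OO_X(1)^{n+1}$ and $N=\bigoplus_i\OO_X(d_i)$.

\begin{lemm}\label{lefaithful}
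Assume that $c\geq6$ and that $X=X_F$ is smooth. Then $\dim R_F^{1,0}$ depends only on the type, and for $p=1,\,2$ the multiplication map
$$R_F^{p,0}\rightarrow\bigoplus_{0\leq q\leq m-p}{\rm Hom}\,(R_F^{q,\kappa},R_F^{q+p,\kappa})$$
is injective.
\end{lemm}
\begin{proof}
The space $R_F^{1,0}$ is the cokernel of $H^0(T_{\PP^n|X})\rightarrow H^0(N)$. The kernel of this map is $H^0(\Omega_X^{m-1}(-\kappa))$, which vanishes by (\ref{eqvan}) and (\ref{eqkappa}). This proves the first assertion.

Let $\Sigma$ be the kernel of the Jacobian matrix $E\rightarrow N$. It is an extension of $T_X$ by $\OO_X$. As the sheaves $\OO_X(a)$ have no intermediate cohomology, the exact sequence
$$0\rightarrow{\textstyle\bigwedge^q}\Sigma\rightarrow{\textstyle\bigwedge^q}E\rightarrow\cdots\rightarrow E\otimes\Sym^{q-1}N\rightarrow\Sym^qN\rightarrow0$$
gives maps $R_F^{q,a}\rightarrow H^q(\bigwedge^q\Sigma(a))$, which are isomorphisms for $q<m$. The resulting maps $\rho:R_F^{q,a}\rightarrow H^q(\bigwedge^qT_X(a))$ take products to cup-products, up to nonzero constants.

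The map $\rho$ is injective on $R_F^{1,0}$ by the normal bundle sequence. It is also injective on $R_F^{2,0}$. Indeed, in view of the exact sequence
$$0\rightarrow{\textstyle\bigwedge^2}T_X\rightarrow{\textstyle\bigwedge^2}T_{\PP^n|X}\rightarrow T_{\PP^n|X}\otimes N\rightarrow\Sym^2N\rightarrow0,$$
it suffices to show that $H^1(\bigwedge^2T_{\PP^n|X})=0$. This group is $H^1(\Omega_{\PP^n}^{n-2}(n+1)_{|X})$, which the exterior powers of the Euler sequence identify with the degree $n+1$ part of ${\rm Tor}^S_{n-3}(B,\C)$. The latter lives in degrees $\geq2(n-3)$, and $2(n-3)>n+1$ because $n\geq8$.

Next, $\rho$ is surjective in bidegree $(m-p,2\kappa)$. This is clear if $m=p$. Otherwise its cokernel embeds in $H^{m-p+1}(\bigwedge^{m-p-1}T_X(2\kappa))$, which is dual to $H^{p-1}(\Omega_X^{m-p-1}(-\kappa))$. This last group vanishes by (\ref{eqvan}), as $m+\kappa\geq5$.

By Serre duality, a nonzero $v\in R_F^{p,0}$ therefore satisfies $v\,R_F^{m-p,2\kappa}\neq0$. Write $m-p=q+q'$ with $|q-q'|\leq1$. Then $2q+\kappa$ and $2q'+\kappa$ are nonnegative, so every monomial of bidegree $(m-p,2\kappa)$ is a product of monomials of bidegrees $(q,\kappa)$ and $(q',\kappa)$. Hence $v\,R_F^{q,\kappa}\neq0$.
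\end{proof}

\subsection{Reduction to Theorem \ref{theoalg}}
The passage from an infinitesimal statement to a generic Torelli theorem goes back to \cite{donagi}. For rational Hodge structures we argue as in \cite[Section 1.1]{voisin}. We may assume $c(D)\geq6$. Let $\mathcal{U}\subset P^{1,0}$ be the open set parameterizing smooth complete intersections, and let $G$ be the group of bigraded automorphisms of $P$. This group is connected, it preserves the projective equivalence class of $X_F$, and the tangent space at $F$ to the orbit of $F$ is $J_F^{1,0}$.

By the algebraicity of loci of Hodge classes \cite{cdk}, the pairs $(F,F')$ with isomorphic rational Hodge structures form a countable union of irreducible closed $G\times G$-invariant subvarieties $\Gamma_k\subset\mathcal{U}\times\mathcal{U}$. Moreover the two variations of Hodge structure become isomorphic on a finite cover of each $\Gamma_k$.

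\begin{claim}\label{claimgamma}
Assume Theorem \ref{theoalg}. Let $\Gamma\subset\Gamma_k$ be an irreducible closed $G\times G$-invariant subvariety dominating the first factor. Then $X_F$ and $X_{F'}$ are projectively equivalent for general $(F,F')\in\Gamma$.
\end{claim}
\begin{proof}
Let $\Theta$ be the image in $R_F^{1,0}\oplus R_{F'}^{1,0}$ of the tangent space to $\Gamma$. It surjects onto the first summand. For $(u,u')\in\Theta$, the isomorphism of Hodge structures intertwines the actions of $u$ and $u'$. By Theorem \ref{theojac} and Lemma \ref{lefaithful} for $p=1$, $\Theta$ is the graph of an injective map $R_F^{1,0}\rightarrow R_{F'}^{1,0}$, which is bijective for dimension reasons. By the case $p=2$, this map identifies the kernels appearing in Theorem \ref{theoalg}.

The tangent space to $\Gamma$ contains $0\oplus J_{F'}^{1,0}$, so $\Gamma$ also dominates the second factor. Thus both $F$ and $F'$ lie in the open set of Theorem \ref{theoalg}.
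\end{proof}

The inequivalent pairs in $\Gamma_k$ form an invariant constructible set. By Claim \ref{claimgamma}, no component of its closure dominates the first factor. Hence Theorem \ref{theoalg} implies Theorem \ref{theomain}.

\section{Depth of generic Jacobian rings in low degree}\label{secdepth}

\subsection{Free variables}
In this subsection $F\in P^{1,0}$ is arbitrary, and so are the numbers of variables. We denote by $z_v$ all the variables, by $(q_v,a_v)$ their bidegrees, and we put $F_v=\partial F/\partial z_v$. The {\it weight} of an element of bidegree $(q,a)$ is $(D+1)q+a$. Every variable has positive weight. We say that a complex is {\it $K$-acyclic} if its homology groups $H_i$, $i>0$, vanish in weights $\leq K$.

The $F_v$ satisfy the Euler relation $\sum_va_vz_vF_v=0$. We take it into account, following Tate \cite{tate}, by forming the differential graded algebra
$$\KK_F=P\otimes{\textstyle\bigwedge}(\theta_v)\otimes\C[\gamma],\qquad\partial\theta_v=F_v,\quad\partial\gamma=\sum_va_vz_v\theta_v.$$
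Here $\theta_v$ has homological degree $1$ and the bidegree of $F_v$, while $\gamma$ has homological degree $2$ and bidegree $(1,0)$. We have $H_0(\KK_F)=R_F$. As all the generators have positive weight, a nonzero element of bidegree $(q,a)$ and weight $w$ satisfies $q\leq w$ and $q+a\leq w$.

\begin{Defi}\label{defireg}
A set $Z$ of variables is $K$-free for $F$ if $\KK_F/(Z)$ is $K$-acyclic. We say that $F$ is $K$-regular if

(i) the set $\{x_1,\ldots,x_K,y_1,\ldots,y_K\}$ is $K$-free;

(ii) $\dim\,(S^{d_1}v)>c\,\dim S^{d_1-3}$ for every nonzero bihomogeneous $v\in R_F$ of weight $\leq K-D$.
\end{Defi}

The purpose of this section is to prove the following.

\begin{prop}\label{propreg}
Given $K\geq D$, a generic $F$ is $K$-regular for all types with $m\geq2$ and $c$ large enough in terms of $K$ and $D$.
\end{prop}

We write $\Kos(g)$ for the Koszul complex of a sequence $g$.

\begin{lemm}\label{lefree}
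Let $Z_1\sqcup Z_2$ be $K$-free for $F$. Let $g=(g_1,\ldots,g_r)$, $r\geq0$, be bihomogeneous elements of $\C[Z_1]$ whose Koszul complex over $\C[Z_1]$ is $K$-acyclic.

(a) The complex $\KK_F/(Z_2)\otimes_{\C[Z_1]}\Kos(g)$ is $K$-acyclic.

(b) Suppose that each $g_j$ has bidegree $(1,-1)$ or $(0,e)$, with $2\leq e\leq D$. Introduce new variables $z_j^+$, of bidegree $(0,1)$ or $(1,-e)$ accordingly. Then $Z_2\cup\{z_1^+,\ldots,z_r^+\}$ is $K$-free for $F^+=F+\sum_jz_j^+g_j$.
\end{lemm}
\begin{proof}
The terms of $\KK_F/(Z_2)$ are free over $\C[Z_1]$. In weights $\leq K$ we may thus replace $\Kos(g)$ by $\C[Z_1]/(g)$. This module is filtered by weight, with graded pieces which are sums of copies of $\C$, and $\KK_F/(Z_2)\otimes_{\C[Z_1]}\C$ is $K$-acyclic. This proves (a). The complex in (a) is equal to $\KK_{F^+}/(Z_2,z_1^+,\ldots,z_r^+)$, which proves (b).
\end{proof}

Taking $Z_2=\emptyset$ in (a), we get:

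\begin{coro}\label{corofree}
If $Z$ is $K$-free, then $\KK_F$ is $K$-acyclic, and every bihomogeneous regular sequence of $\C[Z]$ is a regular sequence on $R_F$ in weights $\leq K$.
\end{coro}

\subsection{The case of large dimension}

\begin{lemm}\label{lecore}
Given $K\geq D$ and $r\geq1$, there is an integer $c_0$ with the following property. If $m\geq c\geq c_0$ and $X_F$ is smooth, then $F$ satisfies condition (ii) of Definition \ref{defireg}, and $\{x_1,\ldots,x_r\}$ is $K$-free after a linear change of the coordinates $x_j$.
\end{lemm}
\begin{proof}
Define $K_r=K$ and $K_i=K_{i+1}+(2K_{i+1}+1)(K_{i+1}+1)$ for $0\leq i<r$. We take $c_0>2K_0+r+1$, and will enlarge it below.

The derivatives $\partial F/\partial y_i=f_i$ form a regular sequence. Dividing $\KK_F$ by them and by the corresponding $\theta_v$, we get a quasi-isomorphic complex $C$ of free $B$-modules. Its part $C_q$ of bidegree $(q,*)$ has length $\leq2q$. The associated complex of sheaves on $X$ is the $q$-th graded symmetric power of $\OO_X\rightarrow E\rightarrow N$, so its only homology is $\bigwedge^qT_X=\Omega_X^{m-q}(-\kappa)$, in degree $q$. For $2q<m$ it follows that
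$$H_j(C)^{q,a}=H^{q-j}(X,\Omega_X^{m-q}(a-\kappa)).$$
In weights $\leq K_0$ we have $2q<m$ and $q+a<m+\kappa$, so these groups vanish for $j>0$ by (\ref{eqvan}). Thus $C$ is $K_0$-acyclic.

Suppose that we have found linear forms $\ell_1,\ldots,\ell_i$, with $0\leq i<r$, forming a regular sequence on $B$ and such that $\overline{C}=C/(\ell_1,\ldots,\ell_i)$ is $K_i$-acyclic. Put $\overline{B}=B/(\ell_1,\ldots,\ell_i)$ and $M=H_0(\overline{C})$.

\begin{claim}\label{claimgrowth}
If $v\in M^{q,a}$ is nonzero of weight $\leq K_{i+1}$, and $1\leq k\leq K_{i+1}+1$, then
$$\dim\,(S^kv)\geq(m-r-2K_0)^k/k!.$$
\end{claim}
\begin{proof}
Let $\mathfrak{a}\subset\overline{B}$ be the ideal generated by the forms of degree $k$ which kill $v$. Suppose that its height is $>2q$. As $\overline{B}$ is Cohen--Macaulay, there is then a regular sequence $h$ of $2q+1$ such forms, and $v$ gives a nonzero class of weight $\leq K_i$ in $H_{2q+1}(\Kos(h)\otimes M^{q,*})$. In these weights this group equals $H_{2q+1}(\overline{C}_q/(h))$, which is zero since $C_q$ has length $\leq2q$. This is a contradiction.

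Hence $\overline{B}/\mathfrak{a}$ has Krull dimension $\geq m+1-i-2q$, and contains a polynomial ring on that many linear forms. Its degree $k$ part is isomorphic to $S^kv$.
\end{proof}

For $i=0$ and $k=d_1$, the claim gives condition (ii) when $c_0$ is large, since $c\dim S^{d_1-3}\leq(2m+1)^{d_1-2}$.

We now show that multiplication by a general $\ell\in S^1$ is injective on each $M^{q,a}$ of weight $w\leq K_{i+1}$. We use the classical device of differentiating a generic relation (see for example \cite{bfp}). Suppose that the kernel is nonzero for general $\ell$, and let $v_0\neq0$ belong to it. The kernels form a vector bundle near $\ell$, so for every $x\in S^1$ there is a power series $\sum_jt^jv_j$ with coefficients in $M^{q,a}$ which is killed by $\ell+tx$. Then $xv_{j-1}=-\ell v_j$, hence $x^kv_0=\pm\ell^kv_k$. Since the $k$-th powers span $S^k$, and there are at most $3m+1$ variables, we get
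$$\dim\,(S^kv_0)\leq\dim M^{q,a}\leq(3m+2)^w.$$
For $k=K_{i+1}+1$ and $c_0$ large, this contradicts Claim \ref{claimgrowth}.

It follows that $\overline{C}/(\ell_{i+1})$ is $K_{i+1}$-acyclic for a general $\ell_{i+1}$. By induction $C/(\ell_1,\ldots,\ell_r)$ is $K$-acyclic, and this complex is quasi-isomorphic to $\KK_F/(\ell_1,\ldots,\ell_r)$.
\end{proof}

\subsection{Specialization to sparse equations}
Lemma \ref{lefree} (b) uses up the free variables $Z_1$ and creates a new one for each $g_j$. The next lemma shows that one can create more than one uses. Sparse systems with small overlaps play a similar role in lower bounds for the polynomial calculus \cite{ar}.

\begin{lemm}\label{leblock}
Given $K$, there is an integer $p\geq K$ with the following property. Let $Z$ consist of $p$ variables $x_j$ and $p$ variables $y_i$. For any list of at most $4p$ bidegrees, each equal to $(1,-1)$ or to $(0,e)$ with $2\leq e\leq D$, there is a sequence $g$ in $\C[Z]$ with these bidegrees whose Koszul complex is $K$-acyclic.
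\end{lemm}
\begin{proof}
Put $l=2K+1$, $h=2lD$ and $p=h^{2h}/2$. We identify $Z$ with the grid $\{1,\ldots,h\}^{2h}$, the $x_j$ being the points whose coordinates have even sum. There are $4p$ lines parallel to the axes, and each contains $lD$ variables of each kind. Assign distinct lines to the members of the list. Let $g_j$ be a sum of $l$ pairwise coprime squarefree monomials of the required bidegree, in the variables of the $j$-th line. Each of these monomials involves at least two variables.

Give $\Kos(g)$ the Hermitian metric for which the elements $e_I\otimes w$, with $w$ a monomial, are orthonormal. The adjoint $\nu^*$ of multiplication by a monomial $\nu$ sends $w$ to $w/\nu$ if $\nu$ divides $w$, and to $0$ otherwise. Hence, for monomials $\mu$ and $\nu$,
\begin{equation}\label{eqcomm}
[\nu^*,\mu]\,w=\begin{cases}\mu w/\nu&\text{if $\nu$ divides $\mu w$ but not $w$,}\\0&\text{otherwise.}\end{cases}
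\end{equation}
The differential is $\partial=\sum_j\iota_jg_j$, where $\iota_j$ is contraction with the $j$-th dual basis vector, and
$$\partial\partial^*+\partial^*\partial=\sum_jg_jg_j^*+\sum_j\iota_j^*\iota_j[g_j^*,g_j]+\sum_{j\neq k}\iota_k^*\iota_j[g_k^*,g_j].$$
We estimate the three sums in homological degree $i>0$ and weight $\leq K$, where $w$ involves at most $K$ variables. The first is nonnegative. By (\ref{eqcomm}), the operator $[g_j^*,g_j]$ multiplies $w$ by the number of monomials of $g_j$ which do not divide $w$. So the second sum is $\geq i(l-K)$.

For the third, fix $e_I\otimes w$ and $j\in I$. Suppose that $[\nu^*,\mu]w\neq0$, where $\mu$ occurs in $g_j$ and $\nu$ occurs in $g_k$, $k\neq j$. Then $\mu$ and $\nu$ have a common variable $z$, which is the intersection point of the two lines, and $\nu/z$ divides $w$. So the $k$-th line joins the $j$-th line to a variable of $w$ lying off the $j$-th line. Through a point off a given line there is at most one line of the grid meeting that line. There are thus at most $K$ possibilities for $k$, and $k$ determines $z$, $\mu$ and $\nu$. The third sum is therefore a Hermitian matrix whose columns have $\ell^1$-norm $\leq iK$, so its operator norm is $\leq iK$.

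The Laplacian is thus $\geq i(l-2K)>0$, and the homology vanishes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propreg}]
Condition (i) is Zariski open in $F$. Where it holds, the spaces $R_F^{q,a}$ of weight $\leq K$ form vector bundles by Corollary \ref{corofree}, so $K$-regularity is open as well. We construct a polynomial satisfying (i), without asking that it define a smooth variety.

Let $p$ be given by Lemma \ref{leblock}, and $c_0$ by Lemma \ref{lecore} for $r=2p$. We start from a smooth complete intersection of dimension $\max(m,c_0)$, whose degrees are the last $c_0$ of the $d_i$. In suitable coordinates it has a $K$-free set of $2p$ variables $x_j$. We apply Lemma \ref{lefree} (b) to appropriate powers of $p$ of these variables, so as to add the preceding $p$ variables $y_i$. We now have a $K$-free set containing $p$ variables of each kind.

The number of variables still to be added is, for each kind, between $c-2c_0-p$ and $c$. Put $b=\lceil c/2p\rceil$. For $c$ large, we can distribute these variables into $b$ groups, each containing between $p$ and $2p$ variables of each kind, and we can number the variables so that the last group contains $x_1,\ldots,x_K,y_1,\ldots,y_K$. We add the groups one after the other by Lemmas \ref{leblock} and \ref{lefree} (b). Each step removes $p$ variables of each kind from the $K$-free set and adjoins the new group to it. The final polynomial has the required type and satisfies (i).

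If $m\geq c$, condition (ii) holds for generic $F$ by Lemma \ref{lecore}. Suppose $m<c$. The final $K$-free set contains at least $c-2c_0-bp\geq c/4$ variables $x_j$. By Corollary \ref{corofree}, no nonzero form of degree $d_1$ in these variables kills a nonzero $v$ of weight $\leq K-D$. Hence, for $c$ large,
$$\dim\,(S^{d_1}v)\geq(c/4)^{d_1}/d_1!>(2c)^{d_1-2}\geq c\dim S^{d_1-3},$$
and our polynomial satisfies (ii) as well.
\end{proof}

\section{Schiffer variations and the cotangent complex}\label{secschiffer}
From now on we write $d=d_1$. This section is devoted to the following result.

\begin{prop}\label{propschiffer}
For $K$ large enough in terms of $D$, the following holds. Let $F,\,F'$ be $K$-regular of the same type, and let $\varphi:A_{F'}\rightarrow A_F$ be an isomorphism of graded algebras. Then there exist $\lambda\in{\rm GL}(S^1)$ and a linear combination $\eta$ of the $y_i$ with $d_i=d$, such that
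$$\varphi(y_1\ell^d)=\eta\,\lambda(\ell)^d\quad\text{for all }\ell\in S^1.$$
\end{prop}

\subsection{Passage to the limit}
Suppose that the proposition is false, and choose a counterexample $(F_K,F'_K,\varphi_K)$ for each $K$ in an infinite set. Fix a nonprincipal ultrafilter on this set, to which the words ``almost all'' will refer. Each $d_j$ is then constant for almost all $K$.

Given bigraded vector spaces $M_K$, their {\it limit} is the direct sum over $(q,a)$ of the ultraproducts of the $M_K^{q,a}$. (See \cite{ess} for this way of treating graded rings in a growing number of variables.) Passing to the limit is exact, and takes rings to rings and modules to modules. The limit of $\C$ is a field $\Bbbk$. We denote by $P,\,R,\,R'$ the limits of the polynomial rings and of the two Jacobian rings. The isomorphisms $\varphi_K$ identify $R'^{*,0}$ with $A:=R^{*,0}$. Until the end of this section, symbols such as $J/J^2$, $\Omega_P$ or $\Sym^k\Omega_R$ stand for the {\it limits of the corresponding objects}.

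We say that an $R$-module is {\it standard} if it is a limit of free bigraded $R_{F_K}$-modules whose generators have their bidegrees in a fixed finite set. Standard $R'$-modules are defined in the same way.

Put $s=4d+7$. For $1\leq j\leq s$, let $t_j$ and $t'_j$ be the elements of $A^1$ given by $y_jx_j^{d_j}$ in $R$ and in $R'$ respectively. By Corollary \ref{corofree}, the sequence $(t_j)$ is regular on standard $R$-modules, and $(t'_j)$ is regular on standard $R'$-modules. Let
$$U=\bigcup_{i,j}D_+(t_it'_j)\subset{\rm Proj}\,A.$$
For a bigraded module $M$, we denote by $\widetilde{M}$ the sheaf on $U$ associated with $M^{*,0}$.

\begin{lemm}\label{lecoh}
Let $M$ be a standard module over $R$ or $R'$. Then $H^0(U,\widetilde{M}(q))=M^{q,0}$, and $H^i(U,\widetilde{M}(q))=0$ for $0<i<s-1$.
\end{lemm}
\begin{proof}
By symmetry we may assume that $M$ is an $R$-module. Its cohomology is computed by the \v{C}ech double complex $\check{C}(t)\otimes\check{C}(t')\otimes M^{*,0}$. Inverting $t_j$ makes $x_j$ a unit of bidegree $(0,1)$. Hence $M^{*,0}[1/t_j]$ is a localization of a limit of free $A_{F_K}$-modules with generators of bounded degrees. Such a limit is also the part of bidegree $(*,0)$ of a standard $R'$-module. So the local cohomology with respect to $(t')$ of each term of $\check{C}(t)\otimes M^{*,0}$ vanishes in degrees $<s$.

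In degrees $<s-1$, the double complex therefore has the same cohomology as $\check{C}(t)\otimes M^{*,0}$. We conclude by the regularity of $(t_j)$.
\end{proof}

\subsection{Comparison of the cotangent complexes}
Consider the complex of standard modules, placed in cohomological degrees $-2,\,-1,\,0$,
$$L=\Big[R\gamma\rightarrow\bigoplus_vR\,\theta_v\rightarrow\bigoplus_vR\,dz_v\Big],\qquad\gamma\mapsto\sum_va_vz_v\theta_v,\quad\theta_v\mapsto dF_v.$$
The first arrow is injective, as $x_1$ is a nonzerodivisor in $R$. Its cokernel is $J/J^2$, because $H_1(\KK_{F_K})$ vanishes in weights $\leq K$. So $L$ is quasi-isomorphic to $[J/J^2\rightarrow\Omega_P\otimes R]$. Contraction with the two Euler vector fields defines morphisms of complexes
$$\epsilon,\ \iota:L\rightarrow R,\qquad\epsilon(dz_v)=q_vz_v,\quad\iota(dz_v)=a_vz_v.$$
Let $\LL=\widetilde{L}$, and let $\mathcal{S}^k$ be the complex of sheaves associated with the graded symmetric power $\Sym^kL$. The latter is a complex of standard modules in degrees $-2k,\ldots,0$, with $H^0=\Sym^k\Omega_R$. By Lemma \ref{lecoh} and the choice of $s$,
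\begin{equation}\label{eqsections}
\mathbb{H}^0(U,\mathcal{S}^k(q))=(\Sym^k\Omega_R)^{q,0},\quad\mathbb{H}^1(U,\mathcal{S}^k(q))=0\qquad\text{for }k\leq2d+2.
\end{equation}
We define $\LL',\,\epsilon',\,\iota'$ in the same way, starting from $R'$.

\begin{lemm}\label{lealpha}
There exist a morphism $\alpha:\LL'\rightarrow\LL$ in the derived category of $U$, and scalars $\mu,\,\nu\in\Bbbk$ with $\mu\neq0$, such that
$$\iota\circ\alpha=\mu\,\iota',\qquad\epsilon\circ\alpha=\epsilon'+\nu\,\iota'.$$
\end{lemm}
\begin{proof}
For each $K$, let $W_K$ be the space of pairs $(w,w')$ of polynomials of bidegree $(1,0)$ such that $w=\varphi_K(w')$ in $A_{F_K}$. Let $Q$ be the limit of the rings $\Sym W_K$. Each of the two projections induces a surjection $Q\rightarrow P^{*,0}$, and both induce the same surjection $Q\rightarrow A$. Let $I$ be its kernel, and let $\Lambda$ be the complex of sheaves associated with $[I/I^2\rightarrow\Omega_Q\otimes A]$. We claim that the two projections give distinguished triangles
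\begin{equation}\label{eqtriangles}
\Lambda\rightarrow\LL\stackrel{\iota}{\rightarrow}\OO_U\stackrel{\delta}{\rightarrow}\Lambda[1],\qquad\Lambda\rightarrow\LL'\stackrel{\iota'}{\rightarrow}\OO_U\stackrel{\delta'}{\rightarrow}\Lambda[1].
\end{equation}
By symmetry it suffices to treat the first one, and we use the two-term model of $\LL$. The map $\iota$ vanishes on the image of $\Lambda$, so we have to show that, after inverting $t=y_jx_j^{d_j}$, it is surjective with kernel quasi-isomorphic to $\Lambda$.

For each $K$, the localization at $t$ of the polynomial ring is a polynomial ring over $\C[t^{\pm1},x_j^{\pm1}]$ in the elements
$$y_jx_j^{d_j-1}x_i\quad(i\neq j),\qquad y_ix_j^{d_i}\quad(i\neq j),$$
all of bidegree $(1,0)$. Lift these elements and $t$ to $W_K$, and complete them to a basis. The image of each remaining basis vector is a polynomial in the chosen elements and $t^{\pm1}$, with a pole of order $\leq D$ along $t$. Subtracting this polynomial from the basis vector, we get new coordinates $w_b$ on $(\Sym W_K)[1/t]$.

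In each degree, these substitutions and their inverses have poles of order bounded independently of $K$. They are therefore defined on the localized limits. In the new coordinates, $Q[1/t][x_j^{\pm1}]\rightarrow P[1/t]$ is the map which sets all the $w_b$ equal to $0$. Hence, where $t$ is invertible, $\Lambda$ is the direct sum of ${\rm Ker}\,\iota$ and of the acyclic complex given by $w_b\mapsto dw_b$. Moreover $\iota(dx_j/x_j)=1$. This establishes (\ref{eqtriangles}).

We have $\Omega_R^{0,0}=0$, so (\ref{eqsections}) gives $\mathbb{H}^0(U,\LL)=\mathbb{H}^1(U,\LL)=0$. As $H^0(U,\OO_U)=\Bbbk$, the space $\mathbb{H}^1(U,\Lambda)$ has dimension $1$ and is generated by $\delta$. For the same reason it is generated by $\delta'$. Thus $\delta'=\mu\delta$ with $\mu\neq0$, and there is a morphism $({\rm Id},\alpha,\mu)$ from the second triangle to the first.

Finally, $\epsilon$ and $\epsilon'$ restrict to the same map on $\Lambda$, namely contraction with the Euler vector field of $Q$. So $\epsilon\circ\alpha-\epsilon'$ factors through $\iota'$.
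\end{proof}

\subsection{Symmetric differentials}
Let $P_{\rm top}\subset P$ be the limit of the subrings generated by all the $x_j$ and by the $y_i$ with $d_i=d$.

\begin{lemm}\label{lelift}
There is a symmetric multilinear map $\Phi:(P^{0,1})^d\rightarrow P_{\rm top}^{1,0}$ such that

(a) the class of $\Phi(\ell_1,\ldots,\ell_d)$ in $A^1$ is $\varphi(y_1\ell_1\cdots\ell_d)$;

(b) the product $\Phi(\ell_1,\ldots,\ell_d)\,\Phi(\ell_{d+1},\ldots,\ell_{2d})$, computed in $P$, is symmetric in $\ell_1,\ldots,\ell_{2d}$.
\end{lemm}
\begin{proof}
For each $K$, the symmetric algebra of $\Omega_{R_{F_K}}$ is the quotient of the polynomial ring in the $z_v$ and $dz_v$ by the $F_v$ and $dF_v$. These relations lie in the ideal generated by the $z_v$, because all the $d_i$ are $\geq2$. On the other hand, a monomial of bidegree $(q,0)$ in the $z_v$ and $dz_v$ has at most $q(d+1)$ factors, with equality exactly when it involves only $y_i,\,dy_i$ with $d_i=d$. If it contains $q(d+1)$ differentials, it thus has no other factor. So the substitution $dz_v\mapsto z_v$ gives isomorphisms, compatible with products,
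\begin{equation}\label{eqsymbol}
(\Sym^{q(d+1)}\Omega_R)^{q,0}\cong P_{\rm top}^{q,0}.
\end{equation}

Let $\OO'(q,a)$ be the sheaf associated with the shifted module $R'(q,a)$. On $D_+(t'_j)$ it is freely generated by $t_j'^{\,q}x_j^a$. These sheaves are thus invertible on $U$, multiplication identifies $\OO'(q,a)\otimes\OO'(q',a')$ with $\OO'(q+q',a+a')$, and $\OO'(q,0)=\OO_U(q)$. As $\bigoplus_k\mathcal{S}^k$ is a sheaf of graded commutative differential algebras,
$$\mathcal{H}=\bigoplus_{k,q,a}\mathbb{H}^0(U,\mathcal{S}^k\otimes\OO'(q,a))$$
is a commutative ring. Its part with $k=0$ is $R'$, by Lemma \ref{lecoh}.

For $\ell\in P^{0,1}$, the differential $d\ell$ is a section of $\LL'\otimes\OO'(0,1)$. Similarly $dy_1$ is a section of $\LL'\otimes\OO'(1,-d)$. Let $\omega(\ell),\,\omega(y_1)\in\mathcal{H}$ be their images under $\alpha$. By (\ref{eqsections}) and (\ref{eqsymbol}), the product
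$$\Psi(\ell_1,\ldots,\ell_d)=\omega(y_1)\,\omega(\ell_1)\cdots\omega(\ell_d)\in\mathbb{H}^0(U,\mathcal{S}^{d+1}(1))$$
is an element of $P_{\rm top}^{1,0}$. The same two formulas for $q=2$, together with the commutativity of $\mathcal{H}$, show that $\Psi$ satisfies (b).

For $\tau\in\Bbbk$, the map $\epsilon+\tau\iota$ extends to a morphism of differential algebras $\Sym L\rightarrow R$, hence induces a ring homomorphism $\mathcal{H}\rightarrow R'$. By Lemma \ref{lealpha}, it sends $\omega(\ell)$ to $(\nu+\mu\tau)\ell$ and $\omega(y_1)$ to $(1-d(\nu+\mu\tau))y_1$. On $\Sym\Omega_R$ it is the substitution $dx_j\mapsto\tau x_j$, $dy_i\mapsto(1-d_i\tau)y_i$. Computing the image of $\Psi$ in both ways, we find that, in $A^1$,
$$\tau^d(1-d\tau)\,\Psi(\ell_1,\ldots,\ell_d)=(\nu+\mu\tau)^d\big(1-d(\nu+\mu\tau)\big)\,\varphi(y_1\ell_1\cdots\ell_d).$$
Since $\mu\neq0$, we can choose $\tau$ so that both coefficients are nonzero. A scalar multiple $\Phi$ of $\Psi$ then satisfies (a) and (b).
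\end{proof}

\begin{proof}[Proof of Proposition \ref{propschiffer}]
Finitely many identities in $P$ hold simultaneously for almost all $K$, so we can apply unique factorization to them. We write the arguments of $\Phi$ as a product, and put $\Phi_j=\Phi(x_1^{d-j}x_2^j)$.

By Corollary \ref{corofree}, $y_1x_1^{d-1}$ is a nonzerodivisor in $R'$. So $\Phi_0$ and $\Phi_1$ are linearly independent, by (a). Write $\Phi_1/\Phi_0=b/a$, with $a,\,b$ coprime, nonconstant and of the same bidegree. By (b) we have $\Phi_{j+1}\Phi_0=\Phi_j\Phi_1$, hence
$$\Phi_j=\eta\,a^{d-j}b^j\qquad(0\leq j\leq d)$$
for some polynomial $\eta$. Now $\Phi_0$ has degree $1$ in the $y_i$ and degree $d\geq2$ in the $x_j$. So $a$ and $b$ are linear forms in the $x_j$, and $\eta$ is a linear combination of the $y_i$ with $d_i=d$.

Let $\ell\in P^{0,1}$. By (b) again,
$$\Phi(x_1^{d-1}\ell)\,\Phi_d=\Phi(x_2^{d-1}\ell)\,\Phi_1,\qquad\Phi(x_1^{d-1}\ell)^d=\Phi_0^{d-1}\,\Phi(\ell^d).$$
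The first identity shows that $a^{d-1}$ divides $\Phi(x_1^{d-1}\ell)$, and the second one that $\eta$ divides it. Thus $\Phi(x_1^{d-1}\ell)=\eta a^{d-1}\bar\ell$ for a linear form $\bar\ell$, and $\Phi(\ell^d)=\eta\bar\ell^{\,d}$.

It follows that for almost all $K$, {\it every} linear form $\ell$ admits a linear form $\bar\ell$ such that
\begin{equation}\label{eqlos}
\varphi_K(y_1x_1^{d-1}\ell)=\eta_Ka_K^{d-1}\bar\ell,\qquad\varphi_K(y_1\ell^d)=\eta_K\bar\ell^{\,d}\qquad\text{in }A_{F_K}.
\end{equation}
Indeed, a sequence of forms $\ell_K$ violating this would define an element of $P^{0,1}$ contradicting the previous paragraph.

For $K$ large, the left side of the first equation of (\ref{eqlos}) is an injective linear function of $\ell$. By a dimension count, the right side is then an injective function of $\bar\ell$. So $\bar\ell$ is unique, and $\ell\mapsto\bar\ell$ is a linear automorphism. The second equation now says that $(F_K,F'_K,\varphi_K)$ is not a counterexample, which is the desired contradiction.
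\end{proof}

\section{Proof of Theorem \ref{theoalg}}\label{secfin}
Fix $K\geq D(D+3)$ for which Proposition \ref{propschiffer} holds. By Proposition \ref{propreg}, we can choose $c(D)$ so that, for $c\geq c(D)$, the $K$-regular $F$ defining smooth complete intersections form a dense open set. Let $F,\,F'$ belong to this set, and let $\varphi$ be as in Theorem \ref{theoalg}. When the $d_i$ are not all equal, $A_F$ need not be a quadratic algebra, so the following lemma requires an argument.

\begin{lemm}\label{leextend}
The map $\varphi$ extends to an isomorphism of graded algebras $A_{F'}\rightarrow A_F$.
\end{lemm}
\begin{proof}
The algebra $P^{*,0}$ is generated by $P^{1,0}$ with quadratic relations. Indeed, two factorizations of a monomial into monomials of bidegree $(1,0)$ are connected by moves which exchange a variable $x_j$ of one factor with a variable $x_k$ of another. Hence $\varphi$ defines a surjective homomorphism $\psi:P^{*,0}\rightarrow A_F$ which kills $J_{F'}^{1,0}$ and $J_{F'}^{2,0}$.

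The ideal $J_{F'}^{*,0}$ is generated by $J_{F'}^{1,0}$ and by the elements $g=wf'_i$, where $w$ is a monomial of bidegree $(q,-d_i)$ with $1\leq q\leq D$. Let $y_j$ be a variable dividing $w$. If $d_k\geq d-2$, then $d_j+d_k\geq d_i$, so $g\,y_kS^{d_k}$ lies in the ideal of $P^{*,0}$ generated by
$$y_jy_kf'_i\,S^{d_j+d_k-d_i}\subset J_{F'}^{2,0}.$$
Thus $\psi(g)$ is killed by a subspace of $R_F^{1,0}$ of codimension $\leq c\dim S^{d-3}$. In particular $\dim\,(S^dy_1\psi(g))\leq c\dim S^{d-3}$. Condition (ii) of Definition \ref{defireg} gives $y_1\psi(g)=0$, and Corollary \ref{corofree} gives $\psi(g)=0$.

So $\psi$ factors through $A_{F'}$. The same argument applied to $\varphi^{-1}$ provides the inverse.
\end{proof}

We can now apply Proposition \ref{propschiffer}. Let $\chi=\varphi^{-1}$. After a linear change of the coordinates $x_j$ in $F$, we have
\begin{equation}\label{eqnormal}
\chi(\eta g)=y_1g\quad\text{for all }g\in S^d.
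\end{equation}
Of the regularity of $F$, we will only use that some linear form is a nonzerodivisor on $R_F$ in weights $\leq K$. This is not affected by the change of coordinates.

\begin{lemm}\label{lesigma}
There exists $\sigma\in G$ such that $\sigma(J_F^{1,0})=J_{F'}^{1,0}$.
\end{lemm}
\begin{proof}
Let $g,\,g'\in S^{d_i}$ and $h=x_1^{d-d_i}$. We apply $\chi$ to the identity $(y_ig)(\eta g'h)=(y_ig')(\eta gh)$ and use (\ref{eqnormal}). Cancelling $y_1h$ by Corollary \ref{corofree}, we get
$$g'\,\chi(y_ig)=g\,\chi(y_ig')\quad\text{in }R_{F'}.$$
Taking the regular sequence $g=x_1^{d_i}$, $g'=x_2^{d_i}$, we find that $\chi(y_ix_1^{d_i})=r_ix_1^{d_i}$ for some $r_i\in P^{1,-d_i}$. Taking next $g'=x_1^{d_i}$ and cancelling it, we get $\chi(y_ig)=r_ig$ for all $g\in S^{d_i}$.

Let $\sigma$ be the endomorphism of the $S$-algebra $P$ sending $y_i$ to $r_i$. It induces $\chi$ in bidegree $(1,0)$, so it only remains to show that it is bijective. For $e=d_i$ and $u\in P^{1,-e}$, we have
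$$u\in J_F\ \Leftrightarrow\ S^eu\subset J_F\ \Leftrightarrow\ S^e\sigma(u)\subset J_{F'}\ \Leftrightarrow\ \sigma(u)\in J_{F'}.$$
So $\sigma$ induces an injection $R_F^{1,-e}\rightarrow R_{F'}^{1,-e}$. As $e\geq2$, we have $R_F^{1,-e}=\bigoplus_kB^{d_k-e}$, whose dimension depends only on the type. The injection is thus bijective, and $y_i$ lies in $\sigma(P^{1,-e})+(f'_1,\ldots,f'_c)$. Hence the images of the variables under $\sigma$ generate the ideal of all the variables. By the graded Nakayama lemma, $\sigma$ is surjective. It is then bijective in each bidegree.
\end{proof}

We conclude as in Donagi's proof \cite{donagi} that a hypersurface is determined by its Jacobian ideal. Replacing $F$ by $\sigma(F)$, we may assume that $J_F^{1,0}=J_{F'}^{1,0}$. This space contains $F$ and $F'$. Let $F_t=(1-t)F+tF'$. Then $J_{F_t}^{1,0}\subset J_F^{1,0}$, with equality for $t$ in a Zariski open set $\Delta\subset\C$ containing $0$ and $1$.

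The connected curve $\{F_t,\ t\in\Delta\}$ is thus everywhere tangent to the orbits of $G$, and the dimension of these orbits is constant along it. By Mather's lemma \cite[Lemma 3.1]{mather}, a connected submanifold with these two properties lies in a single orbit. Hence $X_F$ and $X_{F'}$ are projectively equivalent. This proves Theorem \ref{theoalg}, and with it Theorem \ref{theomain}. \qed

\end{document}
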